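\documentclass[10pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\f}{\mathbf f}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\EP}{EP}

\begin{document}

\title[The fourth moment in short intervals]{The fourth moment of quadratic Dirichlet $L$--functions in short intervals of $\F_q[x]$}
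\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any odd prime power $q$. We prove that the fourth moment of $L(1/2,\chi_D)$, taken over the square-free $D$ in any single interval of length $|D|^{0.997}$, is given by the complete degree $10$ polynomial of Andrade and Keating, with a power saving. The exponent $0.997$ can be replaced by $O(1/\log q)$, so intervals of length $|D|^\epsilon$ are allowed once $q$ is large. For large $q$ we obtain the same conclusion for higher moments.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the average of $L(1/2,\chi_D)^4$ over square-free polynomials $D$ with many prescribed coefficients. Fix a power $q$ of an odd prime $p$. Put $n=2g+1$, and let $\HH_n$ be the set of monic, square-free polynomials of degree $n$ in $\F_q[x]$. For $0\le h\le n$, an \emph{interval of dimension $h$} is a set $I=\{A+f:\deg f<h\}$, with $A$ monic of degree $n$. It has $q^h$ elements. Throughout,
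$$m=n-h,\qquad \sigma=\frac12+\frac1{2p}.$$
Let $Q$ be the polynomial of degree $10$ predicted by Andrade and Keating, which we recall in \eqref{Q}.

\begin{theorem}\label{main}
Let $q$ be odd, and let $0<\vartheta\le1$ satisfy at least one of the inequalities
\begin{gather}
\big((2-\sigma)\vartheta-1\big)\log q>\pi\sqrt{13(1-\vartheta)/3},\label{cond1}\\
(1-\sigma)\vartheta\log q>30\log2.\label{cond2}
\end{gather}
Then there is $\eta=\eta(q,\vartheta)>0$ such that, for every interval $I$ of dimension $h\ge\vartheta n$,
$$\sum_{D\in I\cap\HH_n}L(\tfrac12,\chi_D)^4=\Big(1-\frac1q\Big)q^h\,Q(n)+O_{q,\vartheta}\big(q^{h-\eta n}\big).$$
In particular, $\vartheta=0.997$ is admissible for every odd $q$, and so is any $\vartheta\le 1$ exceeding $90/\log_2q$.
\end{theorem}

The range \eqref{cond2} comes from a comparison which holds for all moments. It approaches square-root cancellation when $p$ is large.

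\begin{theorem}\label{transfer}
For all $k\ge1$ and every interval $I$ of dimension $h$,
$$\Big|\sum_{D\in I\cap\HH_n}L(\tfrac12,\chi_D)^k-q^{-m}\sum_{D\in\HH_n}L(\tfrac12,\chi_D)^k\Big|\le6\,n^{2k}\,2^{(5k+10)n}\,q^{\sigma h+1}.$$
\end{theorem}

Earlier work deals with the whole family, $h=n$. Adapting the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, Andrade and Keating \cite{AK2} conjectured that the $k$th moment over $\HH_n$ is $q^n(P_k(n)+o(1))$, for an explicit polynomial $P_k$ of degree $k(k+1)/2$. They proved this for $k=1$ \cite{AK1}, and Florea proved it for $k=2,3$ \cite{Fl1}. For $k=4$ and prime $q\equiv1\pmod4$, Florea \cite{Fl2} obtained the first three terms of $P_4$, with error $O(q^ng^{15/2+\epsilon})$. Over $\mathbb Q$, Shen and Stucky \cite{SS} have since obtained four terms.

Diaconu, Pa\c sol and Popa \cite{DPP}, following Whitehead \cite{Wh}, evaluated a multiple Dirichlet series of type $D_4^{(1)}$. This gave them an exact formula for a weighted fourth moment over all monic $D$, square-free or not. By topological methods, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite[Theorem 1.6]{MPPR} proved that
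\begin{equation}\label{large}
q^{-n}\sum_{D\in\HH_n}L(\tfrac12,\chi_D)^k=P_k(n)+O\big(4^{g(k+1)}q^{-(g-17)/34}\big),
\end{equation}
which settles the conjecture when $q$ is very large in terms of $k$. By Theorem \ref{transfer} and \eqref{large}, the $k$th moment over any interval with $h\ge\epsilon n$ is $q^hP_k(n)$ with a power saving, provided $q>q_0(k,\epsilon)$.

We know of no published asymptotic formula, at fixed $q$, for the fourth moment in intervals of length $|D|^\vartheta$ with $\vartheta<1$. We expect that every $\vartheta>0$ is admissible for every odd $q$, but we do not prove this. Our $\eta$ is small, and for $h=n$ it does not reach the term of size about $q^{3n/4}$ predicted in \cite{DT}.

To describe $Q$, write $\z=(z_1,\dots,z_4)$, and let $d(f)$ denote the degree and $|f|=q^{d(f)}$ the norm. With $P$ running over monic irreducibles and the $f_i$ over monic polynomials, put
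\begin{equation}\label{G}
\mathcal G(\z)=\sum_{f=f_1f_2f_3f_4=\square}\frac{\prod_iz_i^{d(f_i)}}{\sqrt{|f|}}\prod_{P|f}\Big(1+\frac1{|P|}\Big)^{-1}=\frac{\mathcal E(\z)}{\prod_{i\le j}(1-z_iz_j)}.
\end{equation}
The Euler product $\mathcal E$ converges absolutely for $|z_i|<q^{1/4}$. Then $P_4=(1-1/q)Q$, where
\begin{equation}\label{Q}
Q(2g+1)=\lim_{\z\to\mathbf 1}\ \sum_{\varepsilon\in\{\pm1\}^4}\mathcal G(z_1^{\varepsilon_1},\dots,z_4^{\varepsilon_4})\prod_iz_i^{-\varepsilon_ig}.
\end{equation}
By \cite[Lemma 2.5.2]{CFKRS}, this equals the contour integral used to define $Q$ in \cite{AK2,Fl2}.

\section{Background and tools}

\subsection{$L$--functions over function fields}
Let $\M_j$ be the set of monic polynomials of degree $j$, also regarded as an affine space. Implied constants may depend on $q$ and $\epsilon$ unless we say otherwise. If $\chi$ is the quadratic character of $\F_q$, then
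$$\chi_D(f)=\Big(\frac Df\Big)=\chi(\Res(f,D)),\qquad\Res(f,D)=\prod_{f(t)=0}D(t).$$
For $D\in\HH_n$ we set
$$\LL_D(z)=\sum_f\frac{\chi_D(f)}{\sqrt{|f|}}z^{d(f)}=\det(1-z\Theta_D),$$
where $\Theta_D\in\mathrm{USp}(2g)$ is the normalized Frobenius class of the curve $y^2=D(x)$. Thus $L(1/2,\chi_D)=\LL_D(1)$.

The intervals of dimension $h$ are the fibres of the map $D\mapsto D/x^{d(D)}$ from $\M_n$ onto the group
$$U_m=(1+x^{-1}\F_q[[x^{-1}]])/(1+x^{-m-1}\F_q[[x^{-1}]]),$$
which has order $q^m$. A character $\psi$ of $U_m$ thus gives a completely multiplicative function on monic polynomials. If $\psi\ne1$, then $\LL(u,\psi)=\sum_f\psi(f)u^{d(f)}$ is a polynomial of degree less than $m$, and we put $\mathfrak s(\psi)=1+\deg\LL(u,\psi)$. We put $\mathfrak s(1)=0$. Since $\psi$ has odd order, $\psi^2$ is a Galois conjugate of $\psi$, and so
\begin{equation}\label{swan}
\mathfrak s(\psi^2)=\mathfrak s(\psi)\le m.
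\end{equation}

Sheaves have coefficients in $\overline{\mathbb Q}_2$, which we identify with $\C$. Cohomology is taken over $\overline\F_q$, and $\Fr$ is the geometric Frobenius. We use the trace formula, Deligne's theory of weights \cite{De}, and standard properties of perverse sheaves \cite{BBD}. Among the latter is Artin's theorem: a perverse sheaf on an affine variety has $H^i=0$ for $i>0$ and $H_c^i=0$ for $i<0$.

We write $\mathcal N_\chi$ and $\mathcal N_\psi$ for the rank one Kummer and Lang sheaves with trace functions $\chi$ and $\psi$. Over $\F_{q^r}$ the trace function of $\mathcal N_\psi$ is $\psi$ composed with the norm. This is nontrivial if $\psi$ is, because the norm is surjective.

\subsection{Preliminary lemmas}
The first lemma is the Lindel\"of bound.

\begin{lemma}\label{lind}
If $\omega$ is a nonprincipal Dirichlet character modulo $f$, then $\LL(u,\omega)\ll|f|^\epsilon$ for $|u|\le q^{-1/2}$. Likewise $\LL_D(z)\ll|D|^\epsilon$ for $|z|\le1$.
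\end{lemma}
\begin{proof}
For $|u|=q^{-1/2-\epsilon}$, Weil's theorem gives
$$\log|\LL(u,\omega)|\le\sum_{j\ge1}\min\big(q^j,d(f)q^{j/2}\big)\frac{|u|^j}j\ll d(f)^{1-\epsilon}.$$
The degree of $\LL(u,\omega)$ is less than $d(f)$, so passing to $|u|=q^{-1/2}$ costs a factor of at most $|f|^\epsilon$. The same proof applies to $\LL_D$.
\end{proof}

As in \cite{BDPW}, we expand the fourth power in symplectic characters. The letter $\nu$ always denotes a partition $\nu_1\ge\dots\ge\nu_4\ge0$. Its transpose $\nu'$ has $\nu_1$ rows, and for $\nu_1\le g$ it indexes an irreducible character $\spc_{\nu'}$ of $\Sp_{2g}$. For any integer vector $\kappa$, we write $|\kappa|$ for the sum of its entries. Let $W$ be the group that permutes and inverts the $z_i$, let $\mathbf g=(g,g,g,g)$, and put
$$\Delta(\z)=\prod_{i<j}(1-z_j/z_i)\prod_{i\le j}(1-z_iz_j),\qquad\xi_\nu(\z)=\sum_{\tau\in W}\tau\Big(\frac{\z^{\nu-\mathbf g}}{\Delta(\z)}\Big).$$
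By Weyl's formulas, $\xi_\nu$ is either zero or, up to sign, an irreducible character of $\Sp_8$, and
\begin{equation}\label{dim}
\xi_\nu(\z)\ll(n+\nu_1)^{16}\qquad(|z_i|=1).
\end{equation}
For $\kappa\in\Z^4$ and $D\in\HH_n$, let $F_\kappa(D)$ be the coefficient of $\z^\kappa$ in $\Delta(\z)\prod_i\LL_D(z_i)$.

\begin{lemma}\label{decomp}
For $D\in\HH_n$ and $\nu_1\le g$ we have $F_\nu(D)=(-1)^{|\nu|}\spc_{\nu'}(\Theta_D)$, and
\begin{equation}\label{expand}
L(\tfrac12,\chi_D)^4=\sum_{\nu_1\le g}\xi_\nu(\mathbf1)F_\nu(D).
\end{equation}
For any $\kappa\in\Z^4$, the function $F_\kappa$ on $\HH_n$ is either zero or equal to $\pm F_\nu$, where $g+1-|g+1-\kappa_1|\le\nu_1\le g$.
\end{lemma}
\begin{proof}
The symplectic dual Cauchy identity \cite[Lemma 4]{BG} reads
$$\prod_i\LL_D(z_i)=\z^{\mathbf g}\sum_{\nu_1\le g}(-1)^{|\nu|}\spc_{\nu'}(\Theta_D)\xi_\nu(\z).$$
With $\rho=(1,2,3,4)$, the Weyl denominator is $\z^{-\rho}\Delta$. Therefore
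$$\z^{-\mathbf g-\rho}\Delta(\z)\prod_i\LL_D(z_i)=\sum_{\nu_1\le g}(-1)^{|\nu|}\spc_{\nu'}(\Theta_D)\sum_{\tau\in W}\operatorname{sgn}(\tau)\,\tau(\z^{\nu-\mathbf g-\rho}).$$
The numbers $g+i-\nu_i$ are positive and strictly increasing in $i$, so the monomials on the right are distinct. The lemma follows on comparing coefficients.
\end{proof}

Each of our sums $T$ can also be formed over $\F_{q^r}$. By the trace formula, the result has the shape $T(r)=\sum_in_i\gamma_i^r$, with distinct $\gamma_i\in\C^\times$ and nonzero integers $n_i$. We call the $\gamma_i$ the \emph{eigenvalues} of $T$, and $\|T\|=\sum_i|n_i|$ its \emph{length}. The length is subadditive. For the sum of a trace function it is at most the sum of the compactly supported Betti numbers.

\begin{lemma}\label{power}
If $T(r)=O(R^r)$ as $r\to\infty$, with any implied constant, then $|T(1)|\le\|T\|R$.
\end{lemma}
\begin{proof}
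The series $\sum_rT(r)u^r$ converges for $|u|<1/R$ and has a pole at each $1/\gamma_i$. Hence $|\gamma_i|\le R$.
\end{proof}

\subsection{Upper bounds on twisted averages}
Let $G$ be monic and let $\phi$ be a virtual character of $\Sp_{2g}$. For an interval $I$ put
$$\Sigma(I)=\sum_{D\in I\cap\HH_n}\chi_D(G)\phi(\Theta_D).$$
In the next two propositions, $C$ depends only on $n$, $\phi$ and $d(G)$. In particular it does not depend on $q$.

\begin{proposition}\label{lef}
For every interval $I$ of dimension $h$, we have $|\Sigma(I)-q^{-m}\Sigma(\M_n)|\le Cq^{\sigma h+1}$.
\end{proposition}

\begin{proposition}\label{van}
If $\phi=\spc_{\nu'}$, then $|\Sigma(\M_n)|\le Cq^{n+1-\nu_1/34}$.
\end{proposition}

Both are proved in Section \ref{averages}, together with Theorem \ref{transfer}.

\subsection{Outline of the proof}
Lemma \ref{power} lets us bound the size and the number of eigenvalues separately. Their size is controlled by the two propositions. For sums over square-free polynomials, our bound for their number is exponential in $n$, and this is enough only when $q$ is large.

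For small $q$ we extend $F_\nu$ to all monic $D$, using the coefficients of the $D_4^{(1)}$ multiple Dirichlet series, and then sieve for square-free $D$. Diaconu used such a sieve for the third moment \cite{Di}, and it was proposed for the fourth in \cite{DPP}. Large square divisors are handled by Lemma \ref{lind}. For a small square divisor $E^2$, and a character $\psi$ of $U_m$, we show that the number of eigenvalues is roughly at most $\exp(\pi\sqrt{13mn/3})$. This is Proposition \ref{betti}, the main new estimate. It is small compared with the saving in size as long as $m/n$ is small, even when $q=3$.

The main term comes from $\psi=1$ and $\nu_1\le n/8$, and it is evaluated by elementary means.

\section{Setup of the problem}

For $\lambda=(\kappa,l)\in\mathbb N^4\times\mathbb N$, let $X_\lambda=\M_{\kappa_1}\times\dots\times\M_{\kappa_4}\times\M_l$. Its points are written $(\f,D)$, and we put $f=f_1f_2f_3f_4$. Following Sawin \cite{Sa2}, define
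$$\K_\lambda=j_{!*}\big(\mathcal N_\chi(\Res(f,D))[|\lambda|]\big)[-|\lambda|],$$
where $j$ is the inclusion of the set $\Res(f,D)\ne0$. Let $a(\f,D)$ be its trace function. Let $H_\lambda^i$ be the $i$th cohomology group of its stalk at the origin $(x^{\kappa_1},\dots,x^{\kappa_4},x^l)$, and put
$$b_\lambda=\sum_i\dim H_\lambda^i,\qquad c_\lambda(q^r)=\sum_i(-1)^i\tr(\Fr^r|H^i_\lambda).$$

Multiplication $X_\lambda\times X_{\lambda'}\to X_{\lambda+\lambda'}$ is \'etale on the set where $fD$ and $f'D'$ are coprime. On that set $\K_{\lambda+\lambda'}$ pulls back to
\begin{equation}\label{fact}
(\K_\lambda\boxtimes\K_{\lambda'})\otimes\mathcal N_\chi\big(\Res(f,D')\Res(f',D)\big),
\end{equation}
since both complexes are intermediate extensions of the same local system. Sawin proves that the $a(\f,D)$ are the coefficients of the axiomatic multiple Dirichlet series, which here has type $D_4^{(1)}$. In particular, if $(\kappa_P,l_P)$ are the valuations of $(\f,D)$ at $P$, then
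\begin{equation}\label{mult}
a(\f,D)=\prod_Pc_{\kappa_P,l_P}(|P|)\,\chi_{D/P^{l_P}}(P)^{|\kappa_P|}.
\end{equation}

We write the roots of $D_4^{(1)}$ as vectors in $\Z^5$, with the central node last. The positive imaginary roots are the multiples of $\delta=(1,1,1,1,2)$, each with multiplicity $4$. Let $\Phi$ be the multiset containing each positive real root once and each positive imaginary root \emph{twice}. Let $\w=(w_1,\dots,w_5)$.

\begin{lemma}\label{stalk}
\textup{(i)} The group $H_\lambda^i$ is pure of weight $i$. It vanishes for odd $i$, and for $i>|\lambda|-2$ when $|\lambda|\ge2$. If $q\equiv1\pmod4$, all its eigenvalues equal $q^{i/2}$.

\textup{(ii)} We have
$$\mathcal B(\w):=\sum_\lambda b_\lambda\w^\lambda=\prod_{\alpha\in\Phi}\big(1+(-\w)^\alpha\big)^{-1}.$$
Hence $b_\lambda\ll_\epsilon e^{\epsilon|\lambda|}$, uniformly in $q$.

\textup{(iii)} For fixed $l$, the function $c_{\kappa,l}$ depends only on the numbers $\min(\kappa_i,l)$. If $l$ is odd, it vanishes when $|\kappa|$ is odd or some $\kappa_i\ge l$.
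\end{lemma}
\begin{proof}
The complex $\K_\lambda$ is pure of weight $0$. It is equivariant for the action of $\mathbb G_m$ in which $c$ scales all roots by $c^2$. This action contracts $X_\lambda$ to the origin, so $H^i_\lambda=H^i(X_\lambda,\K_\lambda)$. The first group has weights $\le i$ and the second has weights $\ge i$, which proves purity. Duality then gives
\begin{equation}\label{ltg}
\sum_{(\f,D)\in X_\lambda(\F_q)}a(\f,D)=q^{|\lambda|}\sum_i(-1)^i\tr(\Fr^{-1}|H^i_\lambda).
\end{equation}
The translates of the origin under $x\mapsto x+c$ form a curve along which the stalks are isomorphic. The support condition for intermediate extensions therefore gives the vanishing for $i>|\lambda|-2$.

Dimensions do not change under extension of the field, so for the rest of (i) and (ii) we assume $q\equiv1\pmod4$. By \cite[Theorem 1.1]{DPP}, the left side of \eqref{ltg} is $q^{|\lambda|/2}Z_\lambda(\sqrt q)$, where the polynomials $Z_\lambda$ are defined by
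\begin{equation}\label{dpp}
\sum_\lambda Z_\lambda(u)\w^\lambda=\frac{\sum_\tau(1|\tau)(\w)}{\prod_{\alpha>0}(1-\w^{2\alpha})^{\operatorname{mult}\alpha}\prod_{j\ge1}(1-u^2\w^{(2j-1)\delta})^2}.
\end{equation}
Here $\tau$ runs over the affine Weyl group, whose simple reflections act by the Chinta--Gunnells rule
$$(\varphi|s_i)(\w)=\frac{w_i(u-w_i)}{1-uw_i}\varphi^+(s_i\w)-w_i\varphi^-(s_i\w).$$
In this rule $s_i$ inverts $w_i$ and multiplies the neighbouring variables by $w_i$, and $\varphi^\pm$ are the parts of $\varphi$ of even and odd total degree in those neighbours.

Comparing \eqref{ltg} and \eqref{dpp} over all extensions of $\F_q$, and using purity, we see that the eigenvalues on $H^i_\lambda$ equal $q^{i/2}$ and that
$$Z_\lambda(u)=\sum_i(-1)^i\dim H^i_\lambda\,u^{|\lambda|-i}.$$
The action preserves the parity of the total degree in $(\w,u)$, so only even $i$ occur. Thus $b_\lambda=(-1)^{|\lambda|}Z_\lambda(-1)$. At $u=-1$ the action becomes $\varphi\mapsto-w_i\varphi(s_i\w)$. By Macdonald's denominator identity, the numerator of \eqref{dpp} is then $\prod_{\alpha>0}(1-\w^\alpha)^{\operatorname{mult}\alpha}$. Since $\prod_j(1-v^{2j-1})^{-1}=\prod_j(1+v^j)$, we obtain the product in (ii). It is holomorphic for $|w_i|<1$, which gives the bound on $b_\lambda$.

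For (iii), the case $l=0$ is trivial. Suppose that $\kappa_1\ge l\ge1$. The map replacing $f_1$ by its remainder modulo $D$ is smooth, and $\Res(f_1,D)$ is $(-1)^{\kappa_1l}$ times the norm of that remainder. Up to this constant twist, $\K_\lambda$ is therefore pulled back from a complex that does not depend on $\kappa_1$. The origin maps to a point with remainder zero. This proves the first claim for even $l$.

Multiplying the remainder by a non-square constant fixes that point and multiplies traces by $(-1)^l$. So $c_{\kappa,l}=0$ if $l$ is odd and $\kappa_1\ge l$. The same holds for the other $\kappa_i$. Finally, scaling all roots by a non-square fixes the origin and multiplies traces by $(-1)^{|\kappa|l}$.
\end{proof}

For $D\in\M_n$ put
$$\mathcal A_D(\z)=\sum_{\f}\frac{a(\f,D)}{\sqrt{|f|}}\prod_iz_i^{d(f_i)}.$$

\begin{lemma}\label{corr}
Write $D=D_0D_1^2$ with $D_0$ monic and square-free. Then
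$$\mathcal A_D(\z)=\prod_i\LL_{D_0}(z_i)\sum_{G|D_1^2}\chi_{D_0}(G)\,\mathcal C_{D_1,G}(\z).$$
The $\mathcal C_{D_1,G}$ are polynomials independent of $D_0$, of degree at most $2d(D_1)$ in each variable, and $\mathcal C_{1,1}=1$. Let $R(D_1)$ be the sum, over all $G$, of the absolute values of their coefficients. Then, uniformly in $q$,
\begin{equation}\label{R}
\sum_{D_1\in\M_j}R(D_1)\ll_\epsilon q^je^{\epsilon j}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{mult}, $\mathcal A_D$ is an Euler product. By Lemma \ref{stalk}(iii), its factor at $P\nmid D_1$ is that of $\prod_i\LL_{D_0}(z_i)$.

Let $P^v\|D_1$ with $v\ge1$, and put $\varepsilon=\chi_{D_0}(P)$. The valuation $l$ of $D$ at $P$ is $2v$ if $\varepsilon=\pm1$, and $2v+1$ if $\varepsilon=0$. By (iii) again, the ratio of the two Euler factors is a polynomial of degree at most $2v$ in each $z_i^{d(P)}$, and it depends only on $P$, $v$ and $\varepsilon$. In both cases (i) and (iii) give
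$$|c_{\kappa,l}(|P|)|\le b_{\kappa,l}|P|^{|\kappa|/2+v-1}.$$
By (ii), the absolute values of the coefficients of the ratio have sum $O_\epsilon(e^{\epsilon v}|P|^{v-1})$. Now interpolate the ratio by a quadratic polynomial in $\varepsilon\in\{0,\pm1\}$, and multiply over $P|D_1$. This gives the stated formula, and
$$\sum_{D_1}\frac{R(D_1)}{|D_1|}e^{-2\epsilon d(D_1)}\le\prod_P\Big(1+\frac{O_\epsilon(1)}{|P|}\sum_{v\ge1}e^{-\epsilon vd(P)}\Big)\ll_\epsilon1.\qedhere$$
\end{proof}

We can now define $F_\kappa(D)$ for every $D\in\M_n$, as the coefficient of $\z^\kappa$ in $\Delta\mathcal A_D$. For $\nu_1\le g$, a character $\psi$ of $U_m$ and a monic square-free $E$, put
$$T_\nu(\psi,E)=\sum_{D\in\M_n,\ E^2|D}\psi(D)F_\nu(D).$$

\begin{lemma}\label{sieve}
If $h\ge2n/3$ and $0\le y\le n/6$, then
$$\sum_{D\in I\cap\HH_n}F_\nu(D)=q^{-m}\sum_\psi\overline{\psi(I)}\sum_{d(E)\le y}\mu(E)T_\nu(\psi,E)+O(q^{h-y+\epsilon n}).$$
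\end{lemma}
\begin{proof}
Insert $\mu^2(D)=\sum_{E^2|D}\mu(E)$. For $d(E)\le y$, detect the condition $D\in I$ by characters. Lemmas \ref{lind} and \ref{corr} give $F_\nu(D)\ll q^{\epsilon n}R(D_1)$. A polynomial $D_1$ of degree $j$ has $O(q^{\epsilon n})$ divisors $E$, and $D_1^2$ divides at most $q^{h-2j}+1$ elements of $I$. By \eqref{R}, the terms with $d(E)>y$ contribute
$$\ll q^{\epsilon n}\sum_{y<j\le n/2}q^j(q^{h-2j}+1)\ll q^{h-y+\epsilon n}.\qedhere$$
\end{proof}

\section{Main term}

\begin{lemma}\label{mt}
We have
$$\sum_{\nu_1\le n/8}\xi_\nu(\mathbf1)\sum_{D\in\HH_n}F_\nu(D)=\Big(1-\frac1q\Big)q^nQ(n)+O(q^{n-n/41}).$$
\end{lemma}
\begin{proof}
For monic $f$, the character $\omega=(\cdot/f)$ is principal exactly when $f$ is a square. Moreover
$$\sum_D\mu^2(D)\chi_D(f)u^{d(D)}=\LL(u,\omega)(1-qu^2)\prod_{P|f}(1-u^{2d(P)})^{-1}.$$
Extract the coefficient of $u^n$ by moving the contour to $|u|=q^{-1/2}$. By Lemma \ref{lind},
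$$\sum_{D\in\HH_n}\chi_D(f)=\mathbf 1_{f=\square}\Big(1-\frac1q\Big)q^n\prod_{P|f}\Big(1+\frac1{|P|}\Big)^{-1}+O(q^{n/2}|f|^\epsilon).$$
If $\nu_1\le n/8$, then $F_\nu$ involves only those $f$ with $d(f)\le|\nu|\le n/2$. Therefore
\begin{equation}\label{small}
\sum_{D\in\HH_n}F_\nu(D)=\Big(1-\frac1q\Big)q^n\mathcal E_\nu+O(q^{3n/4+\epsilon n}),
\end{equation}
where $\mathcal E_\nu$ is the coefficient of $\z^\nu$ in $\Delta\mathcal G=\mathcal E\prod_{i<j}(1-z_j/z_i)$.

Cauchy's estimate gives $\mathcal E_\nu\ll q^{-|\nu|/5}$. The $\mathcal E_\nu$ are the coefficients of the symmetric function $\mathcal E$ in the basis of Schur polynomials, that is,
$$\mathcal E(\z)=\sum_\nu\mathcal E_\nu\sum_{\tau\in S_4}\tau\Big(\frac{\z^\nu}{\prod_{i<j}(1-z_j/z_i)}\Big).$$
So at a general point of the unit torus, the sum in \eqref{Q} equals $\sum_\nu\mathcal E_\nu\xi_\nu(\z)$. By \eqref{dim} this series converges uniformly on the torus. Hence
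$$Q(n)=\sum_\nu\mathcal E_\nu\xi_\nu(\mathbf1)=\sum_{\nu_1\le n/8}\mathcal E_\nu\xi_\nu(\mathbf1)+O(q^{-n/41}).$$
Together with \eqref{small}, this proves the lemma.
\end{proof}

\section{Bounding the contribution from small square divisors}

The following estimate is proved in Section \ref{bettisec}.

\begin{proposition}\label{betti}
Let $\epsilon>0$ and $0\le\theta\le1$. There is a constant $K=K(\epsilon,\theta)\ge1$ such that, whenever $m\le\theta n$,
$$\|T_\nu(\psi,E)\|\le K^{d(E)+1}\exp\Big(\big(\pi\sqrt{13\theta/3}+\epsilon\big)n\Big).$$
\end{proposition}

We pair it with a bound for the size of the eigenvalues.

\begin{lemma}\label{size}
We have
$$|T_\nu(\psi,E)|\le\|T_\nu(\psi,E)\|\times\begin{cases}q^{n+1-\nu_1/34}&\text{if }\psi=1,\\q^{m+\sigma h+1}&\text{if }\psi\ne1.\end{cases}$$
\end{lemma}
\begin{proof}
In this proof the implied constants depend only on $n$. By Lemma \ref{corr}, the terms of $T_\nu(\psi,E)$ with $d(D_1)=j$ form a linear combination of sums
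$$T'=\sum_{D_0\in\HH_{n-2j}}\psi(D_0)\chi_{D_0}(G)F_{\nu-\beta}(D_0),\qquad d(G)\le2j,\quad0\le\beta_i\le2j.$$
The absolute values of the coefficients in this combination have sum $O(q^j)$.

Apply Lemma \ref{decomp} in genus $g-j$. Since $|g-j+1-\nu_1+\beta_1|\le g+1-\nu_1+j$, the function $F_{\nu-\beta}$ is either zero or, up to sign, a symplectic character whose partition has at least $\nu_1-2j$ rows. If $\psi=1$, Proposition \ref{van} gives
$$T'\ll q^{n-2j+1-(\nu_1-2j)/34}\le q^{-j}q^{n+1-\nu_1/34}.$$

Let $\psi\ne1$. If $2j\le h$, split $\M_{n-2j}$ into $q^m$ intervals of dimension $h-2j$. The character $\psi$ is constant on each of them, and these constants have sum zero. Proposition \ref{lef} gives
$$T'\ll q^{m+\sigma(h-2j)+1}\le q^{-j}q^{m+\sigma h+1}.$$
If $2j>h$, the same estimate follows from the trivial bound $T'\ll q^{m+h-2j}$.

Summing over $j$, we obtain the lemma with $O(1)$ in place of the length. This holds over every $\F_{q^r}$, so Lemma \ref{power} applies.
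\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with $h=n$. Let $K=K(10^{-3},0)$, and put $y=\eta_1n$, where $0<\eta_1\le10^{-3}$ and $\eta_1\log K\le10^{-3}$. For $\nu_1>n/8$, Lemmas \ref{sieve} and \ref{size} and Proposition \ref{betti} give
$$\sum_{D\in\HH_n}F_\nu(D)\ll(qK)^ye^{n/1000}q^{n-n/272}+q^{n-y+\epsilon n}\ll q^{n(1+3/1000-1/272)}+q^{n-\eta_1n/2}.$$
Here $3/1000<1/272$. There are $O(n^4)$ partitions to consider, so \eqref{dim}, \eqref{expand} and Lemma \ref{mt} yield
\begin{equation}\label{full}
\sum_{D\in\HH_n}L(\tfrac12,\chi_D)^4=\Big(1-\frac1q\Big)q^nQ(n)+O(q^{n-\eta_0n})
\end{equation}
for an absolute constant $\eta_0>0$.

It remains to compare the sum over $I$ with $q^{-m}$ times \eqref{full}. Under \eqref{cond2}, Theorem \ref{transfer} with $k=4$ does this with a power saving.

Assume \eqref{cond1}, which forces $\vartheta>2/3$, and put $\theta=1-\vartheta$. Let $3\epsilon_1>0$ be the difference between the two sides of \eqref{cond1}. Since $m+\sigma h\le h-((2-\sigma)\vartheta-1)n$, Lemma \ref{size} and Proposition \ref{betti} give
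$$T_\nu(\psi,E)\ll K^{d(E)}q^he^{-2\epsilon_1n}\qquad(\psi\ne1),$$
where now $K=K(\epsilon_1,\theta)$. Take $y=\eta_2n$, where $0<\eta_2\le1/6$ and $\eta_2\log(qK)\le\epsilon_1$. Apply Lemma \ref{sieve} both to $I$ and to $\M_n$. The terms with $\psi=1$ cancel, and we get
$$\sum_{D\in I\cap\HH_n}F_\nu(D)-q^{-m}\sum_{D\in\HH_n}F_\nu(D)\ll q^he^{-\epsilon_1n}+q^{h-\eta_2n/2}.$$
The asymptotic formula now follows from \eqref{dim}, \eqref{expand} and \eqref{full}.

Finally, $\sigma\le2/3$. So \eqref{cond2} holds for $\vartheta>90/\log_2q$. At $\vartheta=0.997$, the left side of \eqref{cond1} is at least $0.3293\log3>0.361$, while the right side is $\pi\sqrt{0.013}<0.359$. \qed

\section{Upper bounds for twisted averages}\label{averages}

\subsection{The length of $\Sigma(I)$}

\begin{lemma}\label{katz}
The length $\|\Sigma(I)\|$ is bounded in terms of $n$, $\phi$ and $d(G)$. If $G=1$ and $\phi(\Theta)=\det(1-\Theta)^k$, it is at most $3n^{2k}2^{(5k+10)n}$.
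\end{lemma}
\begin{proof}
By \cite[Theorem 12]{Ka}, an affine variety given by $N'$ equations of degree at most $d$ in $N$ variables has total compactly supported Betti number at most $3(d+2)^{N+N'}$. We express $\Sigma(I)$ through point counts.

Write $D'$ for the derivative. Then $\mu^2(D)$ is the number of solutions of $UD+VD'=1$ with $d(U)<n-1$ and $d(V)<n$. For $j\le g$, let $N_j(D)$ count the solutions of $D=B^2+AC$ with $A\in\M_j$, $C\in\M_{n-j}$ and $d(B)<j$. Counting square roots of $D$ modulo $A$, we find for square-free $D$ that
$$\sum_{j\le g}N_j(D)u^j\equiv\LL_D(\sqrt q\,u)\frac{1-qu^2}{1-qu}\pmod{u^{g+1}}.$$
Hence the coefficient of $z^j$ in $\LL_D$ is a sum of $j+1$ terms of the form $\pm q^{i/2}N_{j'}(D)$. The coefficients with $j\le g$ generate the character ring of $\Sp_{2g}$. Also $1+\chi_D(G)$ counts the square roots of $\Res(G,D)$. This proves the first claim.

By the functional equation, $\LL_D(1)$ is a sum of $(g+1)^2\le n^2$ such terms. So the $k$th moment over $I$ is a sum of at most $n^{2k}$ point counts, each multiplied by some $\pm q^{i/2}$. Each count has $d=2$, $N\le3n+3kn/2$ and $N'\le2n+kn$. This proves the second claim.
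\end{proof}

\subsection{Proof of Proposition \ref{lef} and Theorem \ref{transfer}}
We extend to twisted coefficients the geometric argument of Sawin \cite{Sa1}, which builds on Hast and Matei \cite{HM}. Our dimension count for the exceptional set adapts his count for the singular locus.

We may assume that $m\ge1$ and that $\phi$ is the character of a representation. Let $S$ be the set of roots of $G$, and put
$$Y=\{(t_1,\dots,t_n):t_i\ne t_j\text{ for }i\ne j,\ t_i\notin S\}.$$
Through $D=\prod_i(x-t_i)$, the quotient $Y/S_n$ parametrizes the $D\in\HH_n$ coprime to $G$. On it, $\chi_D(G)\phi(\Theta_D)$ is the trace function of a self-dual lisse sheaf $\V$, pure of weight $0$. Over $Y$ the $2$-torsion of the Jacobian of $y^2=D(x)$ is constant. So the geometric monodromy group of $\V$ on $Y$ is a pro-$2$ group.

Let $Y_I\subset Y$ be the preimage of $I$, which is smooth of dimension $h$. Put $s=\lfloor n/p\rfloor-\lfloor m/p\rfloor$, so that $s<h/p+1$. We claim that
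\begin{equation}\label{iso}
H^i(Y,\V)\longrightarrow H^i(Y_I,\V)\quad\text{is bijective for }i<h-s-1.
\end{equation}

Assume this for the moment. By the trace formula and Poincar\'e duality,
$$q^{-h}\Sigma(I)=\sum_i(-1)^i\tr\big(\Fr^{-1}|H^i(Y_I,\V)^{S_n}\big),$$
and similarly for $q^{-n}\Sigma(\M_n)$. The $i$th groups have weights $\ge i$. By \eqref{iso}, every eigenvalue of $\Sigma(I)-q^{-m}\Sigma(\M_n)$ then has modulus at most $q^{(h+s+1)/2}\le q^{\sigma h+1}$. Both results follow from Lemma \ref{katz}.

To prove \eqref{iso}, view $Y$ inside $\PP^n$, with coordinates $t_0,\dots,t_n$. It is the complement of the hyperplanes $t_0=0$, $t_i=t_j$ and $t_i=ct_0$, for $i,j\ge1$ and $c\in S$. We have $Y_I=Y\cap Z$, where $Z$ is defined by $m$ equations
$$e_i(t_1,\dots,t_n)=a_it_0^i\qquad(1\le i\le m).$$
Here the $e_i$ are the elementary symmetric functions and the $a_i$ are determined by $I$. At a point of $Z$, call a root $t$ of $D=\prod_{i\ge1}(x-t_i)$ \emph{free} if $t\notin t_0S$ and its multiplicity $k_t$ is prime to $p$. Let $Z_0\subset Z$ be the set of points with fewer than $m$ free roots. It is closed, since the number of free roots cannot increase under specialization.

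\emph{Step 1: $\dim Z_0\le s$.} At a point of $Z_0$ with $t_0=0$, Newton's identities give $\sum_tk_tt^i=0$ for $1\le i\le m$. Fewer than $m$ nonzero roots have $p\nmid k_t$. By Vandermonde's determinant there are none. Hence $e_i=0$ unless $p|i$ and $i>m$, which leaves only $s$ coefficients of $D$. So $\dim(Z_0\cap\{t_0=0\})\le s-1$, and $\dim Z_0\le s$.

\emph{Step 2: base change away from $Z_0$.} Let $j:Y\to\PP^n$ and $j':Y_I\to Z$ be the inclusions. We show that
\begin{equation}\label{bc}
(Rj_*\V)|_Z\longrightarrow Rj'_*\V
\end{equation}
is an isomorphism at each point of $Z\setminus Z_0$.

Moving all copies of a free root $t$ together preserves every hyperplane of the arrangement through the point. The derivative of $D$ in this direction is $-k_tD/(x-t)$. The first $m$ coefficients of $D/(x-t)$ are obtained from $(1,t,\dots,t^{m-1})$ by a unitriangular matrix independent of $t$. There are at least $m$ free roots, so the equations of $Z$ have independent differentials along the intersection of those hyperplanes.

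These equations and a basis of the equations of the hyperplanes are thus part of a system of \'etale coordinates. In these coordinates the triple $(\PP^n,Y,Z)$ takes the form $(\mathbb A^m\times N,\ \mathbb A^m\times N^\circ,\ 0\times N)$, with $N^\circ$ open in $N$. By smooth base change, \eqref{bc} is an isomorphism at our point for the constant sheaf $\F_2$. Since the monodromy is pro-$2$, the reduction of an integral model of $\V$ is an iterated extension of constant sheaves. The assertion for $\V$ follows by Nakayama's lemma.

\emph{Step 3: weak Lefschetz.} The complex $Rj_*\V[n]$ is perverse, and $\PP^n\setminus Z$ is a union of $m$ affine open sets. By Artin's theorem, $H^i_c(\PP^n\setminus Z,Rj_*\V)=0$ for $i\le h$. So $H^i(Y,\V)\to H^i(Z,(Rj_*\V)|_Z)$ is bijective for $i<h$.

Both sides of \eqref{bc} lie in perverse degrees $\ge h$. For the left side, this holds because $Z$ is cut out by $m$ equations. The cone of \eqref{bc} therefore lies in perverse degrees $\ge h-1$. It is supported on $Z_0$, so its cohomology sheaves vanish in degrees below $h-1-s$. This proves \eqref{iso}. \qed

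\subsection{Proof of Proposition \ref{van}}
Keep the notation above, with $\phi=\spc_{\nu'}$. By Lemma \ref{katz} and Deligne's bound, it is enough to show that
\begin{equation}\label{goal}
H_c^{2n-i}(Y/S_n,\V)=0\qquad\text{for }17i\le\nu_1-18.
\end{equation}

Lift $S$ to the Witt vectors of $\overline\F_q$. The arrangement lifts with the same pattern of intersections. Blowing these up in order of increasing dimension \cite{DP}, we obtain a smooth compactification whose boundary has relative normal crossings. The sheaf $\V$ lifts and is tame. Its cohomology is therefore the same on both geometric fibres, compatibly with $S_n$ \cite[Th.\ finitude, Appendice]{SGA}. By Poincar\'e duality, the group in \eqref{goal} becomes $H_i(\Conf_n(\C\setminus S),\V)$, where $\Conf_n$ is the space of $n$-element subsets. The symplectic factor of $\V$ corresponds to the representation $V=V_{\nu'}$ of the braid group $B_n$, through the Burau map $B_n\to\Sp_{n-1}$.

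We use \cite[Proposition 1.5]{MPPR}. It states that, for every partition $\pi$, the stabilization map $H_i(B_l,V_\pi)\to H_i(B_{l+1},V_\pi)$ is bijective for $i\le(l-35)/34$. If $\pi$ has $r$ rows, then $V_\pi=0$ for $l=2r-1$. Consequently $H_i(B_l,V_\pi)=0$ for all odd $l$ when $17i\le r-18$.

Let $l\le n$ be odd. The standard subgroup $B_l\subset B_n$ acts through $\Sp_{l-1}\subset\Sp_{n-1}$. By the branching rule, each constituent of $V$ arises by removing $n-l$ horizontal strips from $\nu'$, and so has at least $\nu_1-(n-l)$ rows. This proves, for odd $l$, that
\begin{equation}\label{braid}
H_i(B_l,V)=0\qquad\text{if }17i+(n-l)+\mathbf1_{l\text{ even}}\le\nu_1-18.
\end{equation}

Next we cut the plane, in the manner of Fox and Neuwirth \cite{FN}. Draw disjoint parallel rays from the points of $S$ to infinity. Their complement is an open disc. Stratify $\Conf_l(\C\setminus S)$ by the number $j$ of points lying on the rays. Each component of a stratum is the product of an open $j$-cell and the configuration space of $l-j$ points in the disc. Its group $H_c^{2l-i}$ is the group $H_{i-j}$ of $B_{l-j}$. So $H_i$ of a local system on $\Conf_l(\C\setminus S)$ vanishes as soon as all these groups $H_{i-j}(B_{l-j},\cdot)$ do.

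This gives \eqref{braid} for even $l$ by induction. The case $l=0$ is vacuous. For $l\ge2$, the fundamental group of the aspherical space $\Conf_{l-1}(\C\setminus0)$ has finite index in $B_l$. By transfer and cutting, it suffices that $H_{i-j}(B_{l-1-j},V)=0$ for all $j\ge0$. Each pair $(i-j,l-1-j)$ satisfies the inequality in \eqref{braid} if $(i,l)$ does.

Finally, cut $\Conf_n(\C\setminus S)$. The rank one factor of $\V$ is trivial on each piece, because $G$ has a square root on the disc. The groups that occur are thus $H_{i-j}(B_{n-j},V)$. By \eqref{braid} they vanish for $17i\le\nu_1-18$, which proves \eqref{goal}. \qed

\section{Upper bounds for Betti numbers}\label{bettisec}

It remains to prove Proposition \ref{betti}. Fix $\psi$. For a finite set $S\subset\overline\F_q$, let $X^S_\lambda\subset X_\lambda$ be the affine open set on which $fD$ has no zero in $S$. By an \emph{$S$-twist} we mean a sheaf
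$$\mathcal T=\mathcal N_\psi(D)\otimes\mathcal N_\chi\Big(\prod_{t\in S}f(t)^{i_t}D(t)^{j_t}\Big),\qquad i_t,j_t\in\Z.$$
We write $\EP$ for the Euler characteristic, which is the same with or without compact supports \cite{La}.

\begin{lemma}\label{euler}
For every $S$-twist $\mathcal T$,
$$\sum_\lambda\EP(X_\lambda^S,\K_\lambda\otimes\mathcal T)(-\w)^\lambda=\prod_{\alpha\in\Phi}(1+\w^\alpha)^{|S|-1+\mathfrak s(\psi^{\alpha_5})}.$$
\end{lemma}
\begin{proof}
Enlarge the field so that $S\subset\F_q$ and $q\equiv1\pmod4$. Then $c_\beta$ is a polynomial and $c_\beta(1)=b_\beta$. For a sum with $T(r)=\sum_in_i\gamma_i^r$, put $T(0)=\sum_in_i$. This is additive and multiplicative in $T$. If $T$ is the sum of the trace function of a complex, then $T(0)$ is its Euler characteristic.

Write $(\f,D)=\prod_{\beta\ne0}(G_\beta^{\beta_1},\dots,G_\beta^{\beta_5})$, with the $G_\beta$ monic, square-free and pairwise coprime. Split the sum of the trace function according to the degrees of the $G_\beta$. By \eqref{mult} and quadratic reciprocity, on each resulting variety of tuples $(G_\beta)$ the summand is
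\begin{equation}\label{untw}
\psi(D)\prod_\beta\prod_{P|G_\beta}c_\beta(|P|)
\end{equation}
times $\chi$ of an invertible regular function. The expression \eqref{untw} is the trace function of a lisse sheaf. To construct it, descend $\bigotimes_\beta(\bigoplus_iH^i_\beta)^{\otimes d(G_\beta)}$ from the cover that orders the roots, and tensor with $\mathcal N_\psi$. A quadratic twist does not change the reduction of a $2$-adic sheaf, so it does not change its Euler characteristic. We may therefore replace the summand by \eqref{untw}.

Choose integers $e_{\beta,i}$ such that
$$\sum_\beta c_\beta(v)\w^\beta=\prod_{\beta\ne0,\ i\ge0}(1-v^i\w^\beta)^{-e_{\beta,i}}.$$
The generating series of the sums of \eqref{untw} is then $\prod_{\beta,i}\LL^S(q^i\w^\beta,\psi^{\beta_5})^{e_{\beta,i}}$, where $\LL^S$ omits the Euler factors at $S$. Over $\F_{q^r}$, the number $q$ and all inverse zeros and poles are raised to the power $r$. Setting $r=0$ gives
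$$\prod_{\beta,i}(1-\w^\beta)^{e_{\beta,i}(|S|-1+\mathfrak s(\psi^{\beta_5}))}.$$
By Lemma \ref{stalk}(ii), $\prod_{\beta,i}(1-\w^\beta)^{e_{\beta,i}}=\prod_{\alpha\in\Phi}(1+(-\w)^\alpha)$. Each factor on the right is either $1-\w^\alpha$ or $(1-\w^{2\alpha})/(1-\w^\alpha)$. The lemma now follows from \eqref{swan}.
\end{proof}

To pass to Betti numbers, we filter the cohomology by pieces that live in a single degree. The use of opposite boundary conditions for this purpose goes back to Beilinson \cite{Be}.

\begin{lemma}\label{cousin}
For every $S$-twist $\mathcal T$, the sum $\sum_i\dim H^i_c(X_\lambda^S,\K_\lambda\otimes\mathcal T)$ is at most the coefficient of $\w^\lambda$ in
$$\mathcal B(\w)\prod_{\alpha\in\Phi}(1+\w^\alpha)^{|S|+\mathfrak s(\psi^{\alpha_5})}.$$
\end{lemma}
\begin{proof}
We work over $\overline\F_q$. Choose a point $o\in\mathbb A^1\setminus S$, and put $S'=S\cup\{o\}$. Let $\overline X_\lambda\supset X_\lambda$ be the projective variety of $5$-tuples of effective divisors on $\PP^1$ with degrees $\lambda$. Let $A_\lambda\subset\overline X_\lambda$ be the affine space of tuples avoiding $o$. Let $\mathcal F_\lambda$ be the extension by zero of $\K_\lambda\otimes\mathcal T[|\lambda|]$ from $X^S_\lambda$ to $\overline X_\lambda$. We must bound the cohomology of $\mathcal F_\lambda$. We write $\mathcal F'_\lambda$ for any complex on $A_\lambda$ formed in the same way from an $S'$-twist on $X_\lambda^{S'}$. All these complexes are perverse, because the open immersions involved are affine.

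\emph{Step 1: a local product structure.} Let $\lambda=\beta+\gamma$, and let $\Omega\subset X_\beta^S\times A_\gamma$ be the set of pairs with disjoint supports. Addition $\Omega\to\overline X_\lambda$ is \'etale. The resultants in \eqref{fact} are products of differences $t'-t$, with $t$ in the first tuple and $t'$ in the second. Write
$$t'-t=(t'-o)\cdot\frac{t'-t}{t'-o}.$$
The factors $t'-o$ change $\mathcal T$ into an $S'$-twist on the second tuple. The product of the fractions is an invertible function on all of $\Omega$, including the points where some $t'=\infty$. It equals $1$ when the first tuple is $\beta o$. So $\mathcal F_\lambda$ pulls back to
\begin{equation}\label{chart}
(\mathcal F_\beta\boxtimes\mathcal F'_\gamma)\otimes\mathcal J,
\end{equation}
where $\mathcal J$ is lisse of rank one on $\Omega$, and trivial on $\{\beta o\}\times A_\gamma$.

\emph{Step 2: the filtration.} Stratify $\overline X_\lambda$ by the multiplicities $\beta$ at $o$. The strata are the images of the immersions $i_\beta:A_\gamma\to\overline X_\lambda$ which add $\beta o$. The complex $R\Gamma(\overline X_\lambda,\mathcal F_\lambda)$ is an iterated extension of the complexes $R\Gamma(A_\gamma,i_\beta^!\mathcal F_\lambda)$. By \eqref{chart} and the K\"unneth formula, $i_\beta^!\mathcal F_\lambda$ is $\mathcal F'_\gamma$ tensored with the costalk of $\mathcal F_\beta$ at $\beta o$. By self-duality and translation invariance of $\K_\beta$, this costalk has total dimension $b_\beta$. Therefore
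\begin{equation}\label{filt}
\dim H^*(\overline X_\lambda,\mathcal F_\lambda)\le\sum_{\beta+\gamma=\lambda}b_\beta\dim H^*(A_\gamma,\mathcal F'_\gamma).
\end{equation}

\emph{Step 3: $H^*(A_\gamma,\mathcal F'_\gamma)$ lies in degree zero.} By Artin's theorem it vanishes in positive degrees. Let $j:A_\gamma\to\overline X_\gamma$ be the inclusion. We claim that $Rj_*\mathcal F'_\gamma$ vanishes at every tuple that meets $S\cup\{\infty\}$.

Write such a tuple as $\gamma_1o+\zeta$ with $\zeta\in A_{\gamma_2}$, and use the chart of Step 1 for $\gamma=\gamma_1+\gamma_2$. The preimage of $A_\gamma$ is defined by a condition on the first tuple only. On it, $\mathcal F'_\gamma$ pulls back to a complex $(\mathcal F'_{\gamma_1}\boxtimes\mathcal F'_{\gamma_2})\otimes\mathcal J$. By the K\"unneth formula, $Rj_*\mathcal F'_\gamma$ pulls back to $(Rj_*\mathcal F'_{\gamma_1}\boxtimes\mathcal F'_{\gamma_2})\otimes\mathcal J$. The stalk of $\mathcal F'_{\gamma_2}$ at $\zeta$ is zero, which proves the claim.

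It follows that $H^*(A_\gamma,\mathcal F'_\gamma)=H_c^*(X^S_\gamma,Rj_*\mathcal F'_\gamma)$. Since $Rj_*\mathcal F'_\gamma$ is perverse and $X_\gamma^S$ is affine, this vanishes in negative degrees. So the dimension on the right of \eqref{filt} is $(-1)^{|\gamma|}\EP(X_\gamma^{S'},\K_\gamma\otimes\mathcal T')$ for some $S'$-twist $\mathcal T'$. Lemma \ref{euler}, applied to $S'$, completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{betti}]
The sum $T_\nu(\psi,E)$ is a combination, with bounded integer coefficients, of boundedly many sums
\begin{equation}\label{piece}
q^{-|\kappa|/2}\sum_{(\f,D)\in X_{\kappa,n}(\F_q),\ E^2|D}a(\f,D)\psi(D),\qquad|\kappa|\le|\nu|\le2n.
\end{equation}
Let $S$ be the set of the $d(E)$ roots of $E$. Stratify the locus $E^2|D$ by the multiplicities $\beta_t\in\mathbb N^5$ at the points $t\in S$. Each stratum is some $X_\gamma^S$. By \eqref{fact}, the restriction of $\K_{\kappa,n}\otimes\mathcal N_\psi$ to it is the tensor product of $\K_\gamma$, an $S$-twist, and a constant complex of total dimension $\prod_tb_{\beta_t}$. By Lemma \ref{cousin} and \eqref{swan}, the length of \eqref{piece} is at most the coefficient of $\w^{(\kappa,n)}$ in
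\begin{equation}\label{major}
\mathcal B(\w)^{d(E)+1}\prod_{\alpha\in\Phi}(1+\w^\alpha)^{d(E)}\prod_{\alpha\in\Phi,\ \alpha_5>0}(1+\w^\alpha)^m.
\end{equation}

This series has nonnegative coefficients. We evaluate it at $w_1=\dots=w_4=e^{-\epsilon}$ and $w_5=e^{-t}$, with $t>0$. The first two factors are at most $K^{d(E)+1}$, where $K$ depends only on $\epsilon$ and $t$.

The finite root system $D_4$ has $1,8,6,8,1$ roots with central coefficient $-2,-1,0,1,2$ respectively. So for $j\ge1$, the number of $\alpha\in\Phi$ with $\alpha_5=j$ is $16$ if $j$ is odd, and $8+2=10$ if $j$ is even. The function $\log(1+e^{-v})$ is convex and decreasing, and its integral over $(0,\infty)$ is $\pi^2/12$. Hence
$$16\sum_{j\text{ odd}}\log(1+e^{-jt})+10\sum_{j\ge2\text{ even}}\log(1+e^{-jt})\le\frac{16+10}{2t}\cdot\frac{\pi^2}{12}=\frac{13\pi^2}{12t}.$$
The coefficient in question is therefore at most
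$$K^{d(E)+1}\exp\Big(\Big(2\epsilon+t+\frac{13\pi^2\theta}{12t}\Big)n\Big).$$
Take $t=\epsilon+\pi\sqrt{13\theta/12}$. Replacing $\epsilon$ by $\epsilon/3$ and enlarging $K$ gives the proposition.
\end{proof}

\end{document}
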